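\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\usepackage[british]{babel}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\one}{\mathbf 1}
\newcommand{\bq}{\mathbf q}\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}

\title{Conflict-free Designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conflict-free matching theorems generally leave some vertices uncovered. We show that for the hypergraphs which encode designs, including partite and coloured designs, there is a conflict-free \emph{perfect} matching. The conflicts are arbitrary, subject only to the boundedness conditions of the approximate theory, and the only further assumption is that a signed design exists.

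This contains the high girth existence theorem of Delcourt and Postle. It also gives resolvable Steiner systems, large sets of Steiner systems and orthogonal arrays of high girth for all parameters, and the exact value of the generalised Ramsey number $r(K_n,C_m,3)$ for all large $n$ in an arithmetic progression.
\end{abstract}

\maketitle

\section{Introduction}

Many objects in design theory are perfect matchings in an auxiliary hypergraph. The basic example is an \emph{$(n,b,t)$-Steiner system}, a collection of $b$-subsets of $[n]$ covering each $t$-subset exactly once. R\"odl~\cite{rodl} constructed approximate Steiner systems. Keevash~\cite{k1} proved that exact ones exist for large $n$ under the necessary divisibility conditions, and Glock, K\"uhn, Lo and Osthus~\cite{gklo} gave a second proof. Keevash~\cite{k2} then treated designs with additional structure, such as resolvable designs and large sets.

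The approximate theory has since become much more flexible. Delcourt and Postle~\cite{dp1}, and Glock, Joos, Kim, K\"uhn and Lichev~\cite{gjkkl}, showed that an almost-perfect matching can avoid any suitably bounded family of forbidden submatchings, called \emph{conflicts}. Joos, Mubayi and Smith~\cite{jms} showed that such a matching can be made to cover a prescribed vertex set, with the help of a reserve of extra vertices which need not all be covered.

An exact design has no such slack, and the exact results known to us concern particular designs and particular conflicts. Kwan, Sah, Sawhney and Simkin constructed Steiner triple systems~\cite{ksss} and Latin squares~\cite{ksss2} of high girth; see also~\cite{lp}. Delcourt and Postle~\cite{dp3} constructed Steiner systems of high girth for all $b$ and $t$.

We prove an exact counterpart of the conflict-free matching theorem for designs. It allows \emph{any} bounded family of conflicts, with no symmetry assumed, and it applies to a class of designs which includes all of those mentioned above.

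\subsection{Conflict-free Design Theorem}

A \emph{typed set} is a finite set partitioned into $s$ labelled classes. The \emph{type} of a subset is the vector of the sizes of its intersections with the classes. Our setup consists of:
\begin{enumerate}[(S1)]
\item integers $q>r\ge1$, $s\ge1$, $\ell\ge2$ and reals $\beta,\mu\in(0,1)$;
\item a type $\bq$ with sum $q$; sets of type $\bq$ are called \emph{blocks};
\item a set $\cT$ of types $\bt\le\bq$ with sum $r$, such that every coordinate is positive in some $\bt\in\cT$; sets with type in $\cT$ are called \emph{edges};
\item a typed set $V$ with between $\mu n$ and $n$ vertices in each class, and the $r$-graph $G$ of all edges in $V$;
\item a hypergraph $\cC$ whose members, the \emph{conflicts}, are sets of pairwise edge-disjoint blocks in $V$.
\end{enumerate}
A \emph{decomposition} of $G$ is a set of blocks in $V$ covering each edge of $G$ exactly once. In a \emph{signed} decomposition, blocks may have arbitrary integer multiplicities. A set of blocks is \emph{$\cC$-free} if it contains no conflict. The boundedness conditions on $\cC$ are those of~\cite{jms}, and are listed in Section~\ref{s:cond}.

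\begin{theorem}\label{t:informal}
If $n$ is sufficiently large, $\cC$ is bounded, and $G$ has a signed decomposition, then $G$ has a $\cC$-free decomposition.
\end{theorem}

The overall strategy is the refined absorption method of Delcourt and Postle~\cite{dp2,dp3}. We set aside a random reserve, build an absorber for every possible remainder of the reserve, and cover all other edges using the theorem of~\cite{jms}. Two ingredients allow us to do this in the present generality. The first is a sparse family of blocks in which every possible remainder has a signed decomposition with small coefficients. Such a family plays the role of the integral absorber in Keevash's short proof~\cite{k3}. We build it by a recursion which needs no description of the divisibility conditions. The second is a gadget which is locally a tree of blocks, obtained from the acyclic groups of Otto~\cite{otto}. It replaces the girth boosters of~\cite{dp3}, and its tree structure is what lets us handle arbitrary conflicts.

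\subsection{Notation}

Every block contains the same number $k\ge2$ of edges. For a block $Q$, let $\partial Q$ be the indicator vector of its edges, and extend $\partial$ linearly. We write $\|\cdot\|$ for the maximum norm. A \emph{family} is a multiset of blocks, identified with its vector of multiplicities. For a hypergraph or family $\cF$, let $\Delta_j(\cF)$ be the largest number of members containing a given $j$-set, and let $\Delta=\Delta_1$. The conflicts of size $j$ form $\cC^{(j)}$.

All parameters other than $n$ are fixed. We write $x\lesssim y$ for $x\le n^{o(1)}y$. An event holds \emph{with very high probability} (wvhp) if it fails with probability $n^{-\omega(1)}$; we take union bounds over polynomially many such events without comment. Inessential roundings are ignored.

\subsection{This paper}

Section~\ref{s:app} gives applications, which are proved in the appendix. Section~\ref{s:cond} contains the formal statement. Section~\ref{s:prep} collects our tools and constructs the two ingredients above, and Section~\ref{s:proof} proves the theorem.

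\section{Applications}\label{s:app}

\subsection{Designs of large girth}

The \emph{girth} of a collection of $b$-sets, with respect to $t$, is the least $j\ge2$ such that some $j$ of the sets span at most $(b-t)j+t$ points. Call $n$ \emph{admissible} if $\binom{b-i}{t-i}$ divides $\binom{n-i}{t-i}$ for all $0\le i<t$. A Steiner system is \emph{resolvable} if it can be partitioned into partitions of $[n]$. A \emph{large set} is a partition of $\binom{[n]}b$ into Steiner systems.

\begin{theorem}\label{t:steiner}
Fix $b>t\ge2$ and $g$, and let $n$ be admissible and sufficiently large.
\begin{enumerate}[(i)]
\item If $b\mid n$, there is a resolvable $(n,b,t)$-Steiner system of girth greater than $g$.
\item There is a large set of $(n,b,t)$-Steiner systems, each of girth greater than $g$.
\end{enumerate}
\end{theorem}

Part (ii) strengthens the main theorem of~\cite{dp3}, which gives one such system; an approximate version of (ii) appears in~\cite{dp1}. To our knowledge both parts are new even for triple systems, where (i) gives Kirkman triple systems of high girth.

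\begin{theorem}\label{t:oa}
Fix $b>t\ge2$ and $g$. For all large $n$ there is a set of words in $[n]^b$ in which any $t$ coordinates take each value in $[n]^t$ exactly once, and which has girth greater than $g$ when the words are viewed as $b$-subsets of $[b]\times[n]$.
\end{theorem}

For $t=2$ this gives $b-2$ mutually orthogonal Latin squares which jointly have high girth. The case $(b,t)=(3,2)$ is due to~\cite{ksss2}.

\subsection{Generalised Ramsey numbers}

Let $r(K_n,C_m,3)$ be the least number of colours in an edge-colouring of $K_n$ in which every $m$-cycle sees at least three colours. Conflict-free matchings were used to show that this is $n/(m-2)+o(n)$, by Joos and Mubayi~\cite{jm} for $m=4$, and in general in~\cite{bbhz,lm}; see also~\cite{jms}. We remove the error term.

\begin{theorem}\label{t:ramsey}
Fix $m\ge4$. For all large $n\equiv m-1\pmod{(m-1)(m-2)}$ we have $r(K_n,C_m,3)=(n-1)/(m-2)$. Consequently $r(K_n,C_m,3)=n/(m-2)+O(1)$ for all $n$.
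\end{theorem}

\section{Conditions for the main theorem}\label{s:cond}

\subsection{Divisibility conditions on $G$}

A vector $h$, indexed by the $r$-subsets of a typed set $W$, is \emph{integral} if $h=\partial c$ for some integer combination $c$ of blocks. It is convenient to let these blocks use additional vertices outside $W$. We assume that $\one_G$ is integral.

If $\one_G=\partial c$ and the entries of $c$ sum to $N$, then $G$ has $N$ times as many edges of each type as a block has. By symmetry and double counting, all edges of $G$ therefore lie in the same number $d=\Theta(n^{q-r})$ of blocks in $V$. Two distinct edges lie in $O(d/n)$ common blocks.

\subsection{Boundedness conditions on $\cC$}

Call two blocks \emph{neighbours} if they form a conflict of size two. We say that $\cC$ is \emph{$(d,\ell,\beta)$-bounded} if
\begin{enumerate}[(C1)]
\item every conflict has between $2$ and $\ell$ members;
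\item $\Delta(\cC^{(j)})\le\ell d^{j-1}$ for all $j$;
\item $\Delta_{j'}(\cC^{(j)})\le d^{j-j'-\beta}$ whenever $2\le j'<j$;
\item each block has at most $d^{1-\beta}$ neighbours containing any given edge;
\item any two edge-disjoint blocks have at most $d^{1-\beta}$ common neighbours.
\end{enumerate}
The same definition applies to conflicts in any hypergraph, whose vertices and edges then take the roles of our edges and blocks. The formal version of Theorem~\ref{t:informal} is as follows.

\begin{theorem}\label{t:main}
Given the data in (S1)--(S3), there is $n_0$ such that the following holds for $n\ge n_0$. If $G$ and $\cC$ are as in (S4) and (S5), $\one_G$ is integral, and $\cC$ is $(d,\ell,\beta)$-bounded, then $G$ has a $\cC$-free decomposition.
\end{theorem}

\section{Preparation for the Proof}\label{s:prep}

\subsection{The Tripartite Matching Theorem}

We use the following special case of the main theorem of Joos, Mubayi and Smith.

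\begin{theorem}[\cite{jms}]\label{t:jms}
For all $k,\ell\ge2$ there is $\eps>0$ such that the following holds for large $D$. Let $P,R$ be disjoint sets with $D\le|P|\le\exp(D^\eps)$. Let $\cH_1$ be a $k$-graph on $P$, let $\cH_2$ be a $k$-graph whose edges have one vertex in $P$ and the rest in $R$, and put $\cH=\cH_1\cup\cH_2$. Suppose that every vertex of $P$ has degree between $D-D^{3/4}$ and $D$ in $\cH_1$, and at least $D^{1-\eps}$ in $\cH_2$. Suppose also that $\Delta(\cH_2)\le D$ and $\Delta_2(\cH)\le D^{1/2}$. Then for every $(D,\ell,1/2)$-bounded conflict hypergraph for $\cH$, some conflict-free matching in $\cH$ covers $P$.
\end{theorem}

This follows from \cite[Theorem~3.1]{jms} under the mixed-bounded conditions (E1)--(E6) of \cite[Section~4.3]{jms}, for which it is proved there. Take their parameter $\eps_1$ small and put $\eps=\eps_1^5$. Their conditions (H1)--(H4) are immediate, and (E1), (E5), (E6) follow from (C1), (C2), (C3). A conflict with $j_2$ edges in $\cH_2$ has unavoidability at most $D^{-(1-\eps)j_2}$. Summing over the at most $D$ edges of $\cH_2$ at a vertex gives (E2) from (C2), and (E3), (E4) from (C3) and (C4).

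\subsection{A moment bound}

The next lemma is a standard form of the high moment method; compare~\cite{jor}.

\begin{lemma}\label{l:moment}
Let $(\xi_i)$ be independent random variables, and let $Y$ be a finite sum of non-negative terms, each depending on $O(1)$ of them. If $\E[Y\mid\xi_i:i\in I]\le M$ always holds when $|I|\le\log^3n$, then $Y\le2M$ wvhp.
\end{lemma}

\begin{proof}
Let $t\le\lceil\log^2n\rceil$. Expand $Y^{t-1}$, and for each product of terms condition on the variables it involves. This gives $\E Y^t\le M\,\E Y^{t-1}$. Apply Markov's inequality to $Y^t$ with $t=\lceil\log^2n\rceil$.
\end{proof}

In particular, a sum $Y$ of independent variables in $[0,y]$ satisfies $Y\lesssim\E Y+y$ wvhp.

\subsection{Locally tree-like gadgets}

For a group $\Gamma$ generated by involutions $(\sigma_f)_{f\in E}$, let $\Gamma[I]=\langle\sigma_f:f\in I\rangle$. By a \emph{coset} we mean a left coset of some $\Gamma[I]$. Otto proved that every finite group with involutive generators is covered by a finite $N$-acyclic one. For the group $\Z_2^E$, this reads as follows.

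\begin{theorem}[Otto~\cite{otto,otto2}]\label{t:otto}
For every finite set $E$ and every $N\ge3$ there is a finite group $\Gamma$, generated by involutions $(\sigma_f)_{f\in E}$, such that
\begin{enumerate}[(i)]
\item some homomorphism $\Gamma\to\Z_2^E$ sends the $\sigma_f$ to the standard basis;
\item $\Gamma[I]\cap\Gamma[J]=\Gamma[I\cap J]$ for all $I,J\subseteq E$;
\item in any cyclic sequence of between $3$ and $N$ cosets in which consecutive cosets intersect, some three consecutive cosets have a common element.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:gadget}
For every $m$ there are finite sets $\Omega^+,\Omega^-$ of blocks, each consisting of edge-disjoint blocks, with $\partial\Omega^+=\partial\Omega^-$, and a block $Q_0\in\Omega^+$, with the following properties.
\begin{enumerate}[(G1)]
\item For each edge $f$ of $Q_0$, the block $Q_f\in\Omega^-$ containing $f$ satisfies $Q_f\cap Q_0=f$. The sets $Q_f\setminus f$ are pairwise disjoint.
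\end{enumerate}
Let the \emph{root} $\cR$ consist either of $Q_0$ alone, or of $Q_0$ and all the $Q_f$, and let $V(\cR)$ be its vertex set. Then
\begin{enumerate}[(G1)]\setcounter{enumi}{1}
\item each non-root block meets $V(\cR)$ in a subset of a single root block;
\item any set of at most $m$ non-root blocks can be ordered so that each block meets the union of $V(\cR)$ and its predecessors in a subset of one of its own edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $[q]$ as a block with edge set $E$, and apply Theorem~\ref{t:otto} with $N=(m+k+1)q$. Put $\Gamma_i=\Gamma[\{f:i\in f\}]$. Our vertices are the pairs $(i,g\Gamma_i)$, placed in the class of $i$; we call $i$ the \emph{label}. Each $g\in\Gamma$ gives a block $Q(g)=\{(i,g\Gamma_i):i\in[q]\}$. Place it in $\Omega^+$ or $\Omega^-$ according as $g$ is a product of an even or an odd number of generators, which is well defined by (i).

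By (ii), the blocks $Q(g)$ and $Q(g')$ share the vertices with labels in $I$ if and only if $g^{-1}g'\in\Gamma[\{f:I\subseteq f\}]$. So distinct blocks meet in a subset of an edge, and the edge of $Q(g)$ labelled $f$ lies in just one other block, namely $Q(g\sigma_f)$. This proves the assertions about $\Omega^\pm$. With $Q_0=Q(1)$ and $Q_f=Q(\sigma_f)$, property (G1) follows from (i).

Given at most $m$ non-root blocks, let $J$ be the graph on their vertices and $V(\cR)$ in which two vertices are adjacent if their cosets intersect. By (iii), $J$ is chordal. Also by (iii), any three pairwise intersecting cosets have a common element. Non-empty intersections of cosets are cosets by (ii), so by induction the same holds for any number of cosets. Hence every clique of $J$ lies in some $Q(g)$. It follows that the given blocks and the root blocks are maximal cliques, and that any two maximal cliques meet in a subset of an edge.

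Weight each pair of maximal cliques by the size of their intersection. As $J$ is chordal, any maximum-weight spanning tree is a clique tree, meaning that the cliques containing a given vertex form a subtree~\cite{bp}. The pairs $Q_0Q_f$ have the largest possible weight $r$, so we can choose the tree such that $\cR$ forms a subtree. This gives (G2). Ordering the given blocks by their distance from this subtree gives (G3).
\end{proof}

\subsection{Sparse signed decompositions}

In this subsection we allow $r=0$, and $\cT$ may be any set of types $\bt\le\bq$ with sum $r$. A typed set is \emph{$n$-balanced} if each class has size between $\mu n$ and $n$, where $\mu>0$ is an arbitrary constant. A family $\cF$ \emph{represents} $h$ if $h=\partial c$ for an integer vector $c$ with $|c|\le\|h\|\cF$ pointwise.

\begin{lemma}\label{l:dense}
If $W$ is $n$-balanced and $n$ is large, then some family $\cF$ of blocks in $W$ with $\Delta_r(\cF)\lesssim1$ represents every integral vector on $W$.
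\end{lemma}

\begin{lemma}\label{l:sparse}
Let $r\ge1$, $0<\alpha<1$ and $\gamma=\alpha(r2^{r+1})^{-r}$. Let $W$ be $n$-balanced, and let $X\subseteq\binom Wr$ satisfy $\Delta_{r-1}(X)\lesssim n^{1-\alpha}$. Then some family $\cF$ of blocks in $W$ with $\Delta_r(\cF)\lesssim1$ and $\Delta_{r-1}(\cF)\lesssim n^{1-\gamma}$ represents every integral vector supported on $X$.
\end{lemma}

Both proofs use a signed version of the cover-down idea of~\cite{gklo}. Say that $\cF$ \emph{moves $X$ into $U$} if, for every integral $h$ supported on $X$, there is an integer vector $c$ with $|c|\le\|h\|\cF$ such that $h-\partial c$ is supported on $\binom Ur$. Note that then $\|h-\partial c\|\le(1+\Delta_r(\cF))\|h\|$.

\subsubsection{The cover-down procedure}

Suppose that $r\ge1$ and that Lemma~\ref{l:dense} holds for all smaller uniformities. The \emph{link} of $h$ at a set $S$ of type $\bt$ is the vector $T\mapsto h(S\cup T)$. If $h$ is integral, then its link is integral for the \emph{link system}, which has block type $\bq-\bt$ and edge types $\bt'-\bt$ for $\bt\le\bt'\in\cT$. Indeed, remove $S$ from the blocks which contain it and discard the others. If there is no such $\bt'$, the link vanishes and $S$ can be ignored below.

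Let $X\subseteq\binom Wr$, let $U$ be a typed set, and let $U^*$ be a copy of $U$ disjoint from $W$. Call $S\subseteq W$ \emph{relevant} if $1\le|S|<r$ or $S\in X$. Suppose that each relevant $S$ has been assigned a sufficiently large balanced set $U_S\subseteq U^*$ of size $O(n)$. We require that $U_S$ contains no copy of a vertex of $S$, and that $U_S\subseteq U_{S'}$ whenever $\emptyset\ne S'\subseteq S$.

Apply Lemma~\ref{l:dense} to the link system of $S$ on $U_S$. Permute each class of $U_S$ uniformly at random, independently for different $S$, and add $S$ to each block. Call the resulting family $\cF_S$. It has $\lesssim|U_S|^{r-|S|}$ members. Thus, for $T\subseteq U_S$ with $|T|\ge r-|S|$,
\begin{equation}\label{e:link}
\text{$T$ lies in $\lesssim1$ members of $\cF_S$, and in $\lesssim|U_S|^{r-|S|-|T|}$ in expectation.}
\end{equation}
Put $\cF_i=\sum_{|S|=i}\cF_S$. For $i'<i$, let $\lambda_{i,i'}$ be the largest number of members of $\cF_i$ containing a given $r$-set with exactly $i'$ vertices in $W$. Define
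\[
B_r=1,\qquad B_{i'}=\sum_{i>i'}\lambda_{i,i'}B_i,\qquad \cF=\sum_{i=1}^rB_i\cF_i.
\]
We claim that, once $U^*$ is identified with $U$, the family $\cF$ moves $X$ into $U$.

Given $h$, we perform stages $i=r,\dots,1$. Before stage $i$, the current vector is integral and supported on sets $S\cup T$ with $S\subseteq W$, $|S|\le i$ and $T\subseteq U^*$, where $S$ is either empty or is relevant with $T\subseteq U_S$. Its entries with $|S|=i$ have absolute value at most $B_i\|h\|$. For each relevant $i$-set $S$, the link at $S$ is therefore integral and supported in $U_S$. So we can cancel it by subtracting $\partial c_S$ for some $c_S$ with $|c_S|\le B_i\|h\|\cF_S$. The other entries affected have the form $S'\cup T$ with $S'\subsetneq S$ and $T\subseteq U_S$. The nesting of the sets $U_S$ and the definition of $B_{i'}$ now give the required properties for the next stage.

After stage $1$ the vector is supported in $U^*$. The identification of $U^*$ with $U$ is injective on each block of $\cF$, so it commutes with $\partial$. This proves the claim. The identification increases each $\Delta_j(\cF)$ by a factor of at most $2^j$.

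\subsubsection{Proof of Lemma~\ref{l:dense}}

We use induction on $r$. For $r=0$ a single block suffices, so let $r\ge1$. There is a constant $u_0$ for which the following holds.

\begin{claim}\label{c:move}
If $U$ has exactly $u$ vertices in each class, where $u_0\le u\le n$, then some family of blocks in $W\cup U$ with $\Delta_r\lesssim(n/u)^r$ moves $\binom Wr$ into $U$.
\end{claim}

\begin{proof}
Run the procedure with $X=\binom Wr$, letting $U_S$ be $U^*$ with the copies of vertices of $S$ removed. Consider an $r$-set with exactly $i'$ vertices in $W$. If $i'=i$, it lies in $\lesssim1$ members of $\cF_i$. If $i'<i$, then $O(n^{i-i'})$ sets $S$ contribute independently, so \eqref{e:link} and Lemma~\ref{l:moment} give $\lambda_{i,i'}\lesssim(n/u)^{i-i'}$ wvhp. Hence $B_i\lesssim(n/u)^{r-i}$, and the claim follows.
\end{proof}

Call $a>0$ \emph{achievable} if the lemma holds with $\Delta_r(\cF)\lesssim n^a$. First we show that $r$ is achievable. Apply Claim~\ref{c:move} with $U\subseteq W$ and $u=u_0$. The integral vectors on $U$ form a fixed lattice. Write each vector in a basis of this lattice as an integer combination of blocks. These use boundedly many extra vertices, which we may relabel to lie in $W$. The coordinates of a lattice vector $h'$ are $O(\|h'\|)$, so it suffices to add $\lesssim n^r$ copies of each of these boundedly many blocks.

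Next we show that if $a$ is achievable, then so is $ar/(a+r)$. Iterating this gives $r/2,r/3,\dots$, which proves the lemma. Let $m=n^{a/(a+r)}$, choose $U\subseteq W$ with $n/m$ vertices in each class, and let $M$ be a power of two with $m^r\le M<2m^r$. Choose sets $U_1,\dots,U_M\subseteq W$ of the same type as $U$ such that each $r$-set lies in $\lesssim1$ of them; a random choice works. Given an integral $h\ne0$, we proceed in four steps.

\emph{Step 1.} Move $h$ into $U$ by Claim~\ref{c:move}. This uses a family with $\Delta_r\lesssim m^r$, and leaves an integral vector $h'$ with $\|h'\|\lesssim m^r\|h\|$.

\emph{Step 2.} As $a$ is achievable, $h'=\partial c$ for an integer vector $c$ on the blocks in $U$. Write $c=2c_1+c_2$ with $c_2$ taking values in $\{0,1\}$. Each block has $k$ edges, so by the Beck--Fiala theorem~\cite{bf} the support of $c_2$ has a two-colouring with discrepancy at most $2k$ at every edge. Hence $h'$ is the sum of two integral vectors on $U$, each of norm at most $\|h'\|/2+k$. Repeating this, we write $h'=h_1+\dots+h_M$ with each $h_t$ integral on $U$ and
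\[
\|h_t\|\le\|h'\|/M+2k\lesssim\|h\|.
\]

\emph{Step 3.} Move each $h_t$ from $U$ into $U_t$, using Claim~\ref{c:move} with $U$ and $n/m$ in place of $W$ and $n$. Each of these $M$ families has $\Delta_r\lesssim1$, and the resulting vectors have norm $\lesssim\|h\|$.

\emph{Step 4.} Represent the vector on $U_t$ by a family in $U_t$ with $\Delta_r\lesssim(n/m)^a$.

None of these families depends on $h$. Their sum, with those from Steps 3 and 4 repeated $n^{o(1)}$ times, represents $h$. By the choice of the sets $U_t$, it has $\Delta_r\lesssim m^r+M+(n/m)^a\lesssim n^{ar/(a+r)}$. \qed

\subsubsection{Proof of Lemma~\ref{l:sparse}}

Put $\rho_i=n^{-\gamma(r2^{r+1})^i}$ for $0\le i\le r$, so that $\rho_r=n^{-\alpha}$. For $1\le i\le r$ put $v_i=\prod_{j<i}\rho_j^{\binom ij}$. Then $v_i\ge\rho_{i-1}^{2^r}$, so
\begin{equation}\label{e:rho}
\rho_iv_i^{-r}\le\rho_i^{1/2}\le n^{-\gamma}.
\end{equation}
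Choose $U\subseteq W$ with $\rho_0n$ vertices in each class. Every set $S'\subseteq W$ with $1\le|S'|<r$ \emph{accepts} each vertex of $U^*$ independently with probability $\rho_{|S'|}$. For relevant $S$, let $U_S$ consist of the vertices which are accepted by all such $S'\subseteq S$ and are not copies of vertices of $S$. Wvhp each class of $U_S$ has size $(1+o(1))\rho_iv_in$ if $|S|=i<r$, and size $(1+o(1))v_rn$ if $|S|=r$; these sizes are at least of order $n^{1/2}$. Run the procedure, putting $\cF_S=0$ if some class of $U_S$ differs from this size by more than a factor of two.

Fix $S'\subseteq W$ and $T\subseteq U^*$ with $|S'|=i'$ and $|S'|+|T|=j\in\{r-1,r\}$. We count the members of $\cF_i$ containing $S'\cup T$. If $i'=i$, there are $\lesssim1$ when $j=r$, and $\lesssim|U|\lesssim n^{1-\gamma}$ when $j=r-1$.

Now let $i'<i$, so that $|T|\ge r-i$. Condition on the choices of all sets of size less than $i$. The $i$-sets $S\supseteq S'$ then contribute independently, each $\lesssim1$. By \eqref{e:link}, the expected total is
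\[
\lesssim n^{i-i'}\rho_i^{|T|}(\rho_iv_in)^{r-i-|T|}\quad\text{if }i<r,
\qquad
\lesssim\rho_rn^{r-i'}(v_rn)^{-|T|}\quad\text{if }i=r.
\]
Both expressions are at most $n^{r-j}\rho_iv_i^{-r}\le n^{r-j-\gamma}$ by \eqref{e:rho}. So wvhp the total is $\lesssim1+n^{r-j-\gamma}$.

Thus all $\lambda_{i,i'}$ and $B_i$ are $\lesssim1$, and we obtain a family with the required degrees which moves $X$ into $U$. Finally, add $n^{o(1)}$ copies of the family in $U$ from Lemma~\ref{l:dense}. These have $\Delta_r\lesssim1$, and hence $\Delta_{r-1}\lesssim|U|$. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

Let $\ell'=2^{\ell+1}(\ell+1)$, and let $\eps<1$ be given by Theorem~\ref{t:jms} for $k$ and $\ell'$. Put $\eta=\beta/(10\ell)$ and $\alpha=\eta\eps/(4k)$, and let $\gamma$ be as in Lemma~\ref{l:sparse}. We often use the fact that $d^{-\beta}=O(n^{-\beta})$.

\subsection{Proof outline}

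We choose a sparse random reserve $X\subseteq G$, and take the family $\cF$ from Lemma~\ref{l:sparse}. Its blocks overlap, so they cannot be used directly. Instead, we replace each occurrence of an edge $e$ in $\partial\cF$ by a \emph{wire}, which is a block through $e$ with $e$ removed; this is the anti-edge of~\cite{dp2}. We then attach gadgets to the wires. Together these form an absorber $A$, such that $A\cup L$ can be decomposed for every integral $L\subseteq X$ using blocks from one fixed $\cC$-free set.

The gadgets are placed at random, so the conflicts which they induce on the remaining blocks are still bounded. After regularising, we cover all edges outside $A\cup X$ by Theorem~\ref{t:jms}, and absorb the rest.

\subsection{The reserve}

For a block $Q$ and an edge $e$, let $\omega_{Q,j}(e)$ be the number of conflicts of size $j$ which contain $Q$ and another block through $e$. By (C2)--(C4), we have $\omega_{Q,j}(G)=O(d^{j-1})$ and $\omega_{Q,j}(e)\le d^{j-1-\beta}$.

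Include each edge of $G$ in $X$ independently with probability $p=1/\lceil n^\alpha\rceil$. A \emph{reserve block} for $e$ is a block through $e$ whose other edges all lie in $X$. Wvhp,
\begin{enumerate}[(X1)]
\item $\Delta_{r-1}(X)\lesssim n^{1-\alpha}$, and $\omega_{Q,j}(X)\lesssim n^{-\alpha}d^{j-1}$ for all $Q$ and $j$;
\item every edge has at least $p^kd$ reserve blocks;
\item some rational vector $h^*$ in the image of $\partial$ satisfies $\|h^*-\one_X\|\le n^{-1/3}$.
\end{enumerate}
Here (X1) follows from Lemma~\ref{l:moment}. For (X2) use Janson's inequality: the mean is $p^{k-1}d$, and $O(d^2/n)$ pairs of blocks through $e$ share a further edge. For (X3), take
\[
h^*=p\one_G+d^{-1}\partial\partial^{\mathsf T}(\one_X-p\one_G).
\]
Each entry of $h^*-\one_X$ is a combination of the independent centred variables $\one_X(e)-p$, with non-negative coefficients $O(1/n)$ summing to $k-1$. So Hoeffding's inequality applies.

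Fix such an $X$, and let $\cF$ be given by Lemma~\ref{l:sparse} with $W=V$.

\subsection{Placing the wires}

For each edge $e$ we need $(\partial\cF)(e)$ wires at $e$. For each wire, independently choose $\lceil\log^2n\rceil$ uniformly random blocks through $e$ as \emph{candidates}. The edges of a candidate other than $e$, and its vertices outside $e$, are called \emph{new}.

An $i$-set with $i<r$ is contained in the edge $e$ for $\lesssim n^{r-i-\gamma}$ wires, and any $j$ given vertices are new in a given candidate with probability $O(n^{-j})$. So each edge of $G$ is new in $\lesssim n^{-\gamma}$ candidates in expectation, and a similar count applies to all sets of size $r$ or $r-1$. By Lemma~\ref{l:moment}, wvhp the family of all candidates has $\Delta_r\lesssim1$ and $\Delta_{r-1}\lesssim n^{1-\gamma}$, and their new edges have total $\omega_{Q,j}$-weight $\lesssim n^{-\gamma}d^{j-1}$ for all $Q$ and $j$.

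Call a candidate for a wire at $e$ \emph{bad} if one of the following occurs:
\begin{itemize}
\item a new edge lies in $X$ or in a candidate for another wire;
\item a new vertex lies in a member $Q$ of $\cF$ containing $e$, or in a candidate for another wire at an edge of such a $Q$.
\end{itemize}
Condition on candidates for the other wires which satisfy the degree bounds above. Each candidate for the present wire is then bad with probability $\lesssim n^{-\gamma}$, independently. So wvhp every wire has a candidate which is not bad. Fix one, and call it the \emph{wire block}; the wire itself is its set of new edges.

The wires are disjoint from each other and from $X$. The union $Z$ of $X$ and all wires satisfies
\begin{equation}\label{e:Z}
\Delta_{r-1}(Z)\lesssim n^{1-\gamma},\qquad\omega_{Q,j}(Z)\lesssim n^{-\gamma}d^{j-1}\quad\text{for all }Q,j.
\end{equation}

\subsection{Placing the gadgets}

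Take $\Omega^\pm$ from Lemma~\ref{l:gadget} with $m=2\ell$. We use two kinds of root.
\begin{enumerate}[(a)]
\item For each wire at an edge $e\in X$, the wire block plays the role of $Q_0$. The \emph{target} consists of $e$ and the wire. The \emph{on} blocks are those of $\Omega^-$, and the \emph{off} blocks are those of $\Omega^+\setminus\cR$.
\item For each $Q\in\cF$ and each choice of one wire at every edge of $Q$, the block $Q$ plays the role of $Q_0$, and the wire blocks play the roles of the $Q_f$. This agrees with (G1) by our choice of wires. The target is the union of these wires. The on blocks are those of $\Omega^+\setminus\cR$, and the off blocks are those of $\Omega^-\setminus\cR$.
\end{enumerate}
Call the edges of the off blocks \emph{new}. In both cases the on blocks decompose the disjoint union of the target and the new edges. By (G2), every new edge has a vertex outside $V(\cR)$. Hence any edge of a non-root block which lies inside $V(\cR)$ is in the target, and so in $Z$.

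Each wire block and each member of $\cF$ belongs to $\lesssim1$ roots. So an $i$-set lies in a block of $\lesssim n^{r-i-\gamma}$ roots if $i<r$, and of $\lesssim1$ roots if $i=r$.

For each root, independently choose $\lceil\log^2n\rceil$ \emph{candidates}. Each is a uniformly random class-preserving embedding of the gadget into $V$ extending the root. The \emph{blocks of a candidate} are the images of the non-root blocks, and $\cB^+$ is the set of blocks of all candidates. Just as for the wires, (G2) shows that each edge is new in $\lesssim n^{-\gamma}$ candidates in expectation. So wvhp
\begin{equation}\label{e:new}
\text{the new edges of all candidates form an $r$-graph with }\Delta_{r-1}\lesssim n^{1-\gamma}.
\end{equation}

\subsubsection{Counting sets of blocks}

For a set $\cS$ of blocks, put $\theta(\cS)=1$ if some block of $\cS$ has an edge in $Z$, and $\theta(\cS)=n^{-\gamma}$ otherwise. By \eqref{e:Z} and (C2), for every block $Q$ we have
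\begin{equation}\label{e:theta}
\sum_{C\in\cC^{(j)}:\,Q\in C}\theta(C\setminus\{Q\})\lesssim n^{-\gamma}d^{j-1}.
\end{equation}

\begin{claim}\label{c:count}
Let $\omega$ be a non-negative weight function on sets of $j$ blocks, where $1\le j\le2\ell$. Wvhp the $j$-subsets of $\cB^+$ have total weight $\lesssim m_0+m_1$, where
\[
m_0=d^{-j}\sum_{\cS}\theta(\cS)\omega(\cS),\qquad
m_1=\max_{\cS'\ne\emptyset}d^{-(j-|\cS'|)}\sum_{\cS\supseteq\cS'}\omega(\cS).
\]
\end{claim}

\begin{proof}
We first show that a non-empty set $\cS$ of at most $2\ell$ blocks is contained in $\lesssim\theta(\cS)d^{-|\cS|}$ candidates in expectation. There are $O(1)$ ways to assign its blocks to positions in the gadget. Fix one, and order the positions as in (G3). Suppose that the first position has $i\le r$ vertices in $V(\cR)$. These lie in one root block by (G2), so $\lesssim n^{r-i-\gamma}$ roots are possible if $i<r$. If $i=r$, then $\lesssim1$ roots are possible, and there are none unless $\theta(\cS)=1$. The first position has $q-i$ random vertices, and each later one has at least $q-r$ further random vertices. So the probability for each candidate is $O(n^{i-r}d^{-|\cS|})$, which gives the bound.

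Now sum $\omega(\cS)$ over all $\cS$ and all assignments of its blocks to candidates containing them. Condition on at most $\log^3n$ candidates, and let $\cS'$ be the part of $\cS$ assigned to these. There are $n^{o(1)}$ choices for $\cS'$ and its assignment. Apply the bound above to each group of remaining blocks assigned to a common candidate. The terms with $\cS'=\emptyset$ have conditional expectation $\lesssim m_0$, and the others $\lesssim m_1$. Lemma~\ref{l:moment} completes the proof.
\end{proof}

\subsubsection{Induced conflicts}

A block $Q$ is \emph{forbidden} if $Q\in C\subseteq\{Q\}\cup\cB^+$ for some $C\in\cC$. Let $\cC^*$ consist of all sets $C^*$ of at least two blocks such that $C^*\subseteq C\subseteq C^*\cup\cB^+$ for some $C\in\cC$.

Call two distinct blocks \emph{twins} if, for some $j\ge3$, more than $d^{j-1-\beta/2}$ sets of $j-1$ blocks form a conflict with each of them. These are the conflict-sharing pairs of~\cite{gjkkl,jms}. By (C2), (C3) and double counting, each block has $O(d^{1-\beta/2})$ twins.

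The following sets of blocks are \emph{test sets}: all blocks through a given edge; all reserve blocks for a given edge; and all possible images of a given non-root position for a given root. By (X2) and (G3), each test set either has size $\Omega(nd)$, or consists of at least $n^{-\beta/2}d$ blocks with a common edge.

\begin{claim}\label{c:induced}
Wvhp the following hold.
\begin{enumerate}[(B1)]
\item $\Delta(\cC^{*(j)})\le(\ell+1)d^{j-1}$ for all $j$.
\item $\Delta_{j'}(\cC^{*(j)})\lesssim n^{-\beta}d^{j-j'}$ for $2\le j'<j$, and each block has $\lesssim n^{-\beta}d$ neighbours in $\cC^*$ through any given edge.
\item Any two edge-disjoint blocks which are not twins have $\lesssim n^{-\beta/2}d$ common neighbours in $\cC^*$.
\item Each test set $\cY$ contains $\lesssim n^{-\gamma}|\cY|$ forbidden blocks.
\end{enumerate}
\end{claim}

\begin{proof}
The conflicts of $\cC$ itself are handled by (C2)--(C5). For the others we apply Claim~\ref{c:count}, letting $\omega(\cS)$ count the objects in question whose part required to lie in $\cB^+$ is $\cS$. We treat each choice of sizes separately.

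For (B1), fix $Q$ and count conflicts $C^*\mathbin{\dot\cup}\cS$ with $Q\in C^*$, $|C^*|=j$ and $\cS\ne\emptyset$. We have $m_0\lesssim n^{-\gamma}d^{j-1}$ by \eqref{e:theta}. Fixing $Q$ and a non-empty $\cS'$ fixes at least two, but not all, members of the conflict. So $m_1=O(d^{j-1-\beta})$ by (C3).

For the first part of (B2), (C3) directly gives $m_0,m_1=O(d^{j-j'-\beta})$. For the second part, summing (C3) over the $d$ blocks through the given edge gives $m_0=O(d^{1-\beta})$, and $m_1=O(d^{1-\beta})$ as in (B1).

For (B3), fix the blocks $Q,Q'$. We count pairs of conflicts $\{Q,Q''\}\mathbin{\dot\cup}\cS_1$ and $\{Q',Q''\}\mathbin{\dot\cup}\cS_2$, with $\cS=\cS_1\cup\cS_2\ne\emptyset$. If $\cS_1=\cS_2$, there are $O(d^{|\cS|+1-\beta/2})$ pairs, as $Q$ and $Q'$ are not twins. If, say, $\cS_2\not\subseteq\cS_1$, there are $O(d^{|\cS_1|+1})$ choices for the first conflict, and then $O(d^{|\cS_2\setminus\cS_1|-\beta})$ for the second. So $m_0=O(d^{1-\beta/2})$. Now fix $\cS'\ne\emptyset$, which by symmetry we may assume meets $\cS_1$. By (C3) there are $O(d^{|\cS_1\setminus\cS'|+1-\beta})$ choices for the first conflict, and then $O(d^{|\cS_2\setminus(\cS_1\cup\cS')|})$ for the second. So $m_1=O(d^{1-\beta})$.

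For (B4), count conflicts $\{Q\}\mathbin{\dot\cup}\cS$ with $Q\in\cY$. By \eqref{e:theta}, $m_0\lesssim n^{-\gamma}|\cY|$. The terms of $m_1$ with $|\cS'|<|\cS|$ are $O(d^{-\beta}|\cY|)$ by (C3). A term with $|\cS'|=|\cS|$ counts the blocks of $\cY$ which complete $\cS'$ to a conflict. There are at most $\ell d$ of these, and at most $d^{1-\beta}$ if $\cY$ has a common edge, by (C2)--(C4). In all cases $m_1=O(n^{-\beta/2}|\cY|)$.
\end{proof}

\subsubsection{Choosing the gadgets}

Fix a root, and let $\cB'$ be the set of blocks of the candidates for all other roots. Call a candidate for this root \emph{bad} if one of its new edges lies in $Z$ or is new in a candidate for another root. Also call it bad if a non-empty set of its blocks, together with some blocks of $\cB'$, forms a conflict.

The bounds \eqref{e:new} and (B1)--(B4) are monotone, so wvhp they hold for the candidates of the other roots alone. Condition on such an outcome, and define $\cC^*$ and forbidden blocks using $\cB'$ for the moment. We show that a random candidate is bad with probability $o(1)$.

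For the new edges this follows from \eqref{e:Z} and \eqref{e:new}. For conflicts using one block of the candidate it follows from (B4). It remains to bound the probability that $j\ge2$ given positions are mapped to a member of $\cC^*$. Order them as in (G3), and reveal all but the last. The last is then uniformly distributed either on $\Omega(d)$ blocks with a common edge, or on $\Omega(nd)$ blocks. In the first case $\lesssim n^{-\beta}d$ choices complete a member of $\cC^*$, by (B2). In the second case $O(d)$ choices do, by (B1) and (B2).

So wvhp every root has a candidate which is not bad. Fix an outcome with this property which satisfies \eqref{e:new} and (B1)--(B4), and select one such candidate for each root. Let $\cB\subseteq\cB^+$ be the set of blocks of the selected gadgets, and let $A$ consist of their new edges and all the wires. Then $\cB$ is $\cC$-free, $A\cap X=\emptyset$, and $\Delta_{r-1}(A\cup X)\lesssim n^{1-\gamma}$.

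\begin{claim}\label{c:absorb}
If $L\subseteq X$ and $\one_L$ is integral, then $A\cup L$ has a decomposition contained in $\cB$. In particular, $\one_A$ is integral.
\end{claim}

\begin{proof}
Write $\one_L=\partial c$ with $|c|\le\cF$. Each $e\in L$ has at least one wire; choose one, and switch on its gadget of kind (a). The number of wires remaining at any edge $e$ is now $\partial(\cF-c)(e)$. Since $\cF-c\ge0$, we can distribute these wires among the members of the family $\cF-c$ so that each member receives one wire at each of its edges. Switch on the corresponding gadgets of kind (b).

The targets of the gadgets switched on partition the union of $L$ and the wires. So their on blocks, together with the off blocks of all other gadgets, decompose $A\cup L$.
\end{proof}

\subsection{Regularising}

Let $P=G\setminus(A\cup X)$. Call a block \emph{allowed} if all its edges lie in $P$ and it is not forbidden. By (B4) and the degree bound on $A\cup X$, each edge of $P$ lies in $\lesssim n^{-\gamma}d$ blocks which are not allowed. The next claim plays the role of the boost lemma of~\cite{gklo}.

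\begin{claim}\label{c:boost}
There is a weighting $w$ of the allowed blocks, with all weights $(1+o(1))/d$, such that $\|\partial w-\one_P\|\le2n^{-1/3}$.
\end{claim}

\begin{proof}
Let $h$ be a rational vector in the image of $\partial$. A multiple of $h$ is integral, so the family $\cF'$ from Lemma~\ref{l:dense} gives $h=\partial c$ with $c$ rational and $|c|\le\|h\|\cF'$. The same holds for the image of $\cF'$ under any class-preserving permutation of $V$. As $\cF'$ has $\lesssim n^r$ members, averaging over these permutations gives a rational $\psi(h)$ with $\partial\psi(h)=h$ and $\|\psi(h)\|\lesssim\|h\|/d$.

The vector $z=\one_G-\one_A-h^*$ is rational and in the image of $\partial$, and $\|z-\one_P\|\le n^{-1/3}$ by (X3). Let $w_0$ give weight $1/d$ to each allowed block. Put $h_i=z-\partial w_i$, and obtain $w_{i+1}$ from $w_i$ by adding the restriction of $\psi(h_i)$ to the allowed blocks.

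We have $\|h_0\|\lesssim n^{-\gamma}$. Outside $P$, we always have $|h_i|=|z|\le n^{-1/3}$. On $P$, only blocks which are not allowed contribute to $h_{i+1}$, so $|h_{i+1}|\lesssim n^{-\gamma}\|h_i\|$ there. Hence $\|h_i\|\le n^{-1/3}$ for $i=\lceil1/\gamma\rceil$. By then each weight has changed by $\lesssim n^{-\gamma}/d$ in total.
\end{proof}

\subsection{Constructing the decomposition}

Let $D_0=n^\eta$ and $D=D_0+D_0^{2/3}$. Independently sample each allowed block $Q$ with probability $D_0w(Q)$, and each non-forbidden reserve block for an edge of $P$ with probability $D_0/d$. All these probabilities are at most $2D_0/d$. Delete every sampled block which has a sampled twin. Let $\cH_1$ and $\cH_2$ be the remaining blocks of the two kinds, viewed as $k$-graphs on $P\cup X$. We check that wvhp Theorem~\ref{t:jms} applies, with $R=X$, with $\ell'$ in place of $\ell$, and with the members of $\cC^*$ contained in $\cH_1\cup\cH_2$ as conflicts.

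Note that $D_0^\ell n^{-\beta/2}\le1$. So by Lemma~\ref{l:moment}, the number of sampled pairs of twins with one member through a given edge is $\lesssim1$. In the same way, any two edges lie in $\lesssim1$ sampled blocks. Also, by (B2) and (B3), all the quantities bounded in (C3)--(C5) are $\lesssim1$ for the remaining blocks; here we use that no two of them are twins. By (B1) and Lemma~\ref{l:moment}, each block lies in at most
\[
2\big((\ell+1)(2D_0)^{j-1}+n^{o(1)}\big)\le\ell'D^{j-1}
\]
conflicts of size $j$. Thus the conflicts are $(D,\ell',1/2)$-bounded.

By Claim~\ref{c:boost} and Chernoff's inequality, each $e\in P$ has degree $D_0\pm D_0^{2/3}$ in $\cH_1$. By (X2) and (B4), it has degree at least $p^kD_0/4\ge D^{1-\eps}$ in $\cH_2$. Finally $\Delta(\cH_2)\le D$, as every edge lies in only $d$ blocks.

Theorem~\ref{t:jms} now gives a $\cC^*$-free set $\cM$ of edge-disjoint, non-forbidden blocks, which covers $P$ and otherwise uses only edges of $X$. The uncovered part $L$ of $X$ satisfies $\one_L=\one_G-\one_A-\partial\cM$, so $\one_L$ is integral. By Claim~\ref{c:absorb}, we can complete $\cM$ to a decomposition of $G$ using blocks of $\cB$.

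Suppose that this decomposition contains a conflict $C$. Then $C\cap\cM$ is non-empty, since $\cB$ is $\cC$-free. It is not a single block, since that block would be forbidden. So $C\cap\cM\in\cC^*$, a contradiction. \qed

\appendix

\section{Proofs of Applications}

In each application below, blocks lie in $O(d^{j-1})$ conflicts of size $j$, any $j'$ blocks with $2\le j'<j$ lie in $O(d^{j-j'}/n)$ of them, and there are no conflicts of size two. The conflicts are then $(d,\ell,1/(2q))$-bounded for a large constant $\ell$. We silently discard conflicts whose blocks are not edge-disjoint.

For $3\le j\le g$, a \emph{minimal configuration} is a collection of $j$ sets of size $b$ spanning at most $(b-t)j+t$ points, in which any $j'\in[2,j-1]$ of the sets span more than $(b-t)j'+t$ points. A collection of $b$-sets which pairwise share fewer than $t$ points has girth greater than $g$ if it contains no minimal configuration. By counting the points still to be chosen, a given $b$-set lies in $O(n^{(b-t)(j-1)})$ minimal configurations of size $j$. Similarly, $j'\in[2,j-1]$ given sets lie in $O(n^{(b-t)(j-j')-1})$ of them.

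\subsection{Proof of Theorem~\ref{t:steiner}}

Without the girth requirement, both objects exist by Keevash~\cite{k2}. This will give integrality once we encode them as decompositions.

For (i), the number of parallel classes is the integer $\prod_{i=1}^{t-1}(n-i)/(b-i)$. Cancelling the denominator, we can write it as $m_1\cdots m_{t-1}$ with integers $n/(2b!)\le m_i\le n$. Take one class of $n$ points, and further classes of sizes $m_1,\dots,m_{t-1}$. A \emph{colour} is a set consisting of one vertex from each further class. A block consists of $b$ points and a colour. An edge consists either of $t$ points, or of one point and a colour, so $r=t$.

Decompositions correspond to resolvable Steiner systems with labelled parallel classes, and $d=\Theta(n^{b-t}\cdot n^{t-1})$. Let the conflicts be the sets of blocks whose point sets form a minimal configuration. Each block still to be chosen has $O(n^{t-1})$ possible colours, so the counts above give the required bounds. Apply Theorem~\ref{t:main}.

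For (ii), write $\binom{n-t}{b-t}=m_1\cdots m_{b-t}$ in the same way, and define colours and blocks as before. An edge now consists either of $b$ points, or of $t$ points and a colour, so $r=b$. Decompositions correspond to large sets, and $d=\Theta(n^{b-t})$. Let the conflicts be the sets of blocks of a single colour whose point sets form a minimal configuration. The counts above apply directly, and Theorem~\ref{t:main} finishes the proof. \qed

\subsection{Proof of Theorem~\ref{t:oa}}

Take $b$ classes of size $n$. Blocks have one vertex in each class, and edges have one vertex in each of $t$ classes. Then $d=n^{b-t}$, and we take the minimal configurations of blocks as conflicts.

For integrality, let $\delta\in\Z^n$ be a standard basis vector, and consider the following integer combination of blocks:
\[
c=\sum_{I\subseteq[b],\ |I|\le t}n^{t-|I|}\bigotimes_{i\in I}(\one-n\delta)\otimes\bigotimes_{i\notin I}\delta.
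\]
The entries of $\one-n\delta$ sum to zero. So only the terms with $I\subseteq f$ contribute to the marginal of $c$ on a set $f$ of $t$ classes. This marginal is therefore $\bigotimes_{i\in f}\big((\one-n\delta)+n\delta\big)=\one$. Thus $\partial c=\one_G$, and Theorem~\ref{t:main} applies. \qed

\subsection{Proof of Theorem~\ref{t:ramsey}}

A monochromatic path with $m-1$ edges closes to an $m$-cycle with at most two colours. So by the Erd\H os--Gallai theorem~\cite{eg}, every colour class has at most $(m-2)n/2$ edges. This gives the lower bound $(n-1)/(m-2)$ for all $n\ge m$.

For the upper bound, use the encoding from Theorem~\ref{t:steiner}(i) with $b=m-1$ and $t=2$. The given congruence makes $n$ admissible and divisible by $b$. There are $(n-1)/(m-2)$ colours, and $d=\Theta(n^{b-1})$. For even $j\in[4,m]$, a conflict is a cyclic sequence of $j$ blocks alternating between two colours, in which consecutive blocks share exactly one point and all other pairs share none.

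Such a conflict spans $j(b-1)$ points. Given one of its blocks, it remains to choose $j(b-1)-b$ points and one colour, which gives $O(d^{j-1})$ conflicts. Given $j'\in[2,j-1]$ blocks forming $a\ge1$ arcs of the cycle, there remain $(j-j')(b-1)-a$ points and at most one colour to choose. Both colours are already determined if $a=1$. So there are $O(d^{j-j'}/n)$ conflicts, as required.

Take a conflict-free decomposition, and give each edge of $K_n$ the colour of its block. For any two colours, form the bipartite graph whose vertices are the blocks of these colours, with one edge for each point, joining the two blocks which contain it. This graph is simple. It has girth greater than $m$, since a shortest cycle of length at most $m$ would be a conflict.

An $m$-cycle of $K_n$ using only these two colours is an $m$-cycle in the line graph of this bipartite graph. Its $m$ points form a forest, and every cycle in the line graph of a forest comes from a single star. So all $m$ points would lie in one block, which is impossible as $b=m-1$. The bound for general $n$ follows by monotonicity. \qed

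\end{document}
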